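\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\def\a{\alpha}
\def\g{\gamma}
\def\ve{\varepsilon}
\def\vp{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title[Heat kernel estimates and rectifiability]
{Genuinely sharp heat kernel estimates \\ force rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dimension drop for heat kernels off the diagonal. On a Dirichlet space with volume doubling, a Poincar\'e inequality and local dimension $\a$, the heat kernel at almost every pair of points is smaller than $t^{-\a/2}\exp(-d^2/4t)$ by an explicit power of $t$, unless $\a$ equals the dimension of the Cheeger cotangent space. It follows that a lower bound with the exact Gaussian factor forces the dimension to be an integer and the space to be rectifiable. The multiplicative constants are arbitrary, and a small power of $t$ may be lost. We also show that the Li--Yau lower bound with exponential constant $4$ implies rectifiability, constant dimension and Euclidean tangent cones almost everywhere, with no curvature assumption.
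\end{abstract}

\maketitle

\section{Description of results} \label{sec:desc}

Let $X$ be a Harnack space, that is, a strongly local Dirichlet space satisfying volume doubling and the Poincar\'e inequality at bounded scales (see Section \ref{sec:prep}). Denote by $d$ its intrinsic distance, by $V(x,r)$ the volume of the ball $B(x,r)$ and by $p_t(x,y)$ the heat kernel. By the work of Grigor'yan \cite{G1}, Saloff-Coste \cite{SC} and Sturm \cite{St}, these are the spaces on which
\begin{equation} \label{gauss}
\frac{C^{-1}}{V(y,\sqrt t)} \exp\bigg(-\frac{C d^2(x,y)}{t}\bigg) \le p_t(x,y) \le
\frac{C}{V(y,\sqrt t)} \exp\bigg(-\frac{d^2(x,y)}{Ct}\bigg)
\end{equation}
for $t$ in bounded intervals. The class is very large. Besides compact manifolds, it contains all Carnot groups and Laakso's fractal spaces \cite{La} of any real dimension greater than one.

Nowak, Sj\"ogren and Szarek \cite{NSS} call bounds like \eqref{gauss} qualitatively sharp. They speak of genuinely sharp bounds when both sides carry the same exponential factor. To find such bounds is to determine the size of
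$$
q_t(x,y) = p_t(x,y) \exp\bigg(\frac{d^2(x,y)}{4t}\bigg).
$$
This was done in \cite{NSS} for compact rank-one symmetric spaces, Jacobi expansions, the ball and the simplex; see \cite{Ha,Pl} for recent continuations. In all the cases treated in \cite{NSS}, and at almost every pair of points, $q_t(x,y)$ has the same order in $t$ as $p_t(x,x)$. We ask which Harnack spaces can behave in this way. The exponential rate does not distinguish them, since Varadhan's formula remains valid under doubling and the Poincar\'e inequality \cite{Ra}. We show that the polynomial factor does.

Let $n(x)$ be the analytic dimension of $X$ at $x$, that is, the number of coordinates in Cheeger's Rademacher theorem \cite{Ch}. Suppose that $p_t(x,x) = t^{-\a/2+o(1)}$ as $t\to0$, for almost every $x$. It is known that $n(x)\le\a$. Our main result, Theorem \ref{thm:main}, states that for almost every pair $(x,y)$
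\begin{equation} \label{mbnd}
p_t(x,y) \le t^{-\a/2 + \delta(\a,n(x)) - o(1)} \exp\bigg(-\frac{d^2(x,y)}{4t}\bigg), \qquad t \to 0,
\end{equation}
where
\begin{equation} \label{delta}
\delta(\a,n) = \frac{\min\{\a-n,1\}}{1000\,(\a+2)^2}.
\end{equation}
The gain does not depend on the constants in \eqref{gauss}. The model case is the Heisenberg group, where $\a=4$, $n=2$, and Gaveau's explicit analysis \cite{Ga} shows that $q_t(x,y)$ has order $t^{-3/2}$ for almost every pair. By \eqref{mbnd}, a drop of this kind occurs whenever $n<\a$. For instance, it occurs on every Ahlfors regular Harnack space of non-integer dimension. It also occurs for every uniformly subelliptic symmetric operator in divergence form, with measurable coefficients, on a non-abelian Carnot group. We do not claim that the value \eqref{delta} is optimal.

Two structure theorems follow. Theorem \ref{thm:gap} gives an explicit $\delta_\a>0$ such that the bounds
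$$
p_t(x,x) \le C(x)\, t^{-\a/2}, \qquad
p_t(x,y) \ge c(x,y)\, t^{-\a/2+\delta_\a} \exp\bigg(-\frac{d^2(x,y)}{4t}\bigg)
$$
can hold almost everywhere only if $\a$ is an integer and $X$ is $\a$-rectifiable. In Theorem \ref{thm:LY} no dimension is given in advance. We assume only the Li--Yau lower bound \cite{LY} with $4$ in place of $4-\ve$,
\begin{equation} \label{LY}
p_t(x,y) \ge \frac{c}{\sqrt{V(x,\sqrt t)V(y,\sqrt t)}} \exp\bigg(-\frac{d^2(x,y)}{4t}\bigg),
\qquad d(x,y)\le 1, \quad 0<t\le 1.
\end{equation}
We prove that $X$ is then rectifiable of a single integer dimension, with Euclidean tangent cones almost everywhere. Each of the kernels estimated in \cite{NSS} satisfies \eqref{LY}. So does the heat kernel of any closed Riemannian manifold, by the Cheeger--Yau comparison theorem \cite{CY}.

The closest earlier result we know is due to Carron and Tewodrose \cite{CT}. They proved that a space whose heat kernel equals $(4\pi t)^{-\a/2}\exp(-d^2/4t)$ is Euclidean. They also proved that balls are Gromov--Hausdorff close to Euclidean ones if all constants in a two-sided Gaussian bound are close to the Euclidean constants. Our conclusions concern almost every point, but nothing has to be close to its Euclidean value. Under lower Ricci curvature bounds, the conclusions of Theorem \ref{thm:LY} are due to Cheeger and Colding \cite{CC}, Colding and Naber \cite{CN}, Mondino and Naber \cite{MN}, and Bru\`e and Semola \cite{BS}. Their work rests on the Bochner inequality and the splitting theorem, which are not available here.

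The proof of \eqref{mbnd} starts from an uncertainty principle, Lemma \ref{lem:unc}. If $d^2(z,y)$ splits on $S\times S'$, up to $O(t)$, into a function of $z$ plus a function of $y$, then the mean of $q_t$ over $S\times S'$ is at most a constant times $(\mu(S)\mu(S'))^{-1/2}$. So we look for large sets on which the squared distance splits. Cheeger's theorem gives no rate of differentiability, and hence cannot produce a power of $t$. We obtain a rate from the heat kernel itself: where $q_t(\cdot,y)$ is large, the function $d^2(\cdot,y)$ is harmonic on small balls up to a polynomially small error. Serre's compensated integrability \cite{Se1,Se2} then places these functions near a linear space of dimension less than $\a+1/4$. If that dimension exceeds $n(x)$, the eikonal equation places them near a quadric in the linear space. In either case many of them nearly coincide.

We use the integrated maximum principle of Aronson \cite{Ar}, Davies \cite{Da} and Grigor'yan \cite{G2}. The device of pushing data forward to a matrix field on $\R^k$ with controlled divergence appears in \cite{DMR,BW}. For energy measures it is used in recent work on martingale dimension; see \cite{CM,EM}. Those papers bound the analytic or martingale dimension from above, whereas we need a bound from below.

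Section \ref{sec:prep} fixes the setting, states the results we quote and proves four lemmas. The estimate \eqref{mbnd} is proved in Section \ref{sec:upper}. The two structure theorems occupy Sections \ref{sec:gap} and \ref{sec:LY}.

\section{Technical preparation} \label{sec:prep}

We write $a\lesssim b$ if $a\le Cb$ with a constant that does not depend on the variables under discussion, and $a\simeq b$ if $a\lesssim b\lesssim a$. The minimum of $a$ and $b$ is $a\wedge b$. The mean of $f$ over $B$ is denoted by $f_B$ or $\fint_B f$. The Lipschitz constant of $f$ is $\LIP f$, and
$$
\Lip f(x)=\limsup_{z\to x}\frac{|f(z)-f(x)|}{d(x,z)}.
$$

Let $X$ be a locally compact separable metrizable space with more than one point, and let $\mu$ be a Radon measure with full support. Integrals over $X$ are taken with respect to $\mu$. Let $(\cE,\cF)$ be a regular strongly local Dirichlet form on $L^2(\mu)$ with a carr\'e du champ, so that $\cE(f,g)=\int\Gamma(f,g)$. We put $\Gamma(f)=\Gamma(f,f)$. The intrinsic distance is
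$$
d(x,y)=\sup\big\{f(x)-f(y) : f\in\cF_{\rm loc}\cap C(X),\ \Gamma(f)\le 1\big\}.
$$
We call $X$ a \emph{Harnack space} if $d$ is a complete metric inducing the topology and, for each $R<\infty$,
$$
V(x,2r)\lesssim V(x,r), \qquad
\int_{B(x,r)}|f-f_{B(x,r)}|^2\lesssim r^2\int_{B(x,r)}\Gamma(f),
$$
uniformly in $x\in X$, $0<r\le R$ and $f\in\cF_{\rm loc}$. This is assumed from now on. Then $X$ is proper and geodesic, and volumes grow at most exponentially. The semigroup $P_t$ has a continuous kernel satisfying \eqref{gauss}; see \cite{St}.

We say that $X$ is \emph{$n$-rectifiable} if $\mu\ll\cH^n$ and $\mu$-almost all of $X$ is covered by countably many bi-Lipschitz images of compact subsets of $\R^n$. Here $\cH^n$ is Hausdorff measure. The following known results will be used.

\begin{itemize}
\item[(A)] Every locally Lipschitz $f$ belongs to $\cF_{\rm loc}$, and $\Gamma(f)\le(\Lip f)^2$ a.e. \cite[Theorem 2.1]{KZ}.

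\item[(B)] Almost all of $X$ is a countable disjoint union of Borel sets $U_i$, called charts, which carry Lipschitz maps $\vp_i\colon X\to\R^{n_i}$ with the following property. For each Lipschitz $f$ and a.e.\ $x\in U_i$, there is a unique $df(x)\in\R^{n_i}$ such that $\Lip(f-df(x)\cdot\vp_i)(x)=0$ \cite{Ch}, see also \cite{Ke}. We set $n(x)=n_i$ on $U_i$. As $X$ is geodesic, $n(x)\ge1$.

\item[(C)] The image of $\mu|_{U_i}$ under $\vp_i$ is absolutely continuous \cite{DMR}.

\item[(D)] If $U\subset U_i$ is a Borel set and $\cH^{n_i}(U)<\infty$, then $\mu$-almost all of $U$ is covered by countably many bi-Lipschitz images of compact subsets of $\R^{n_i}$. This is \cite[Theorem 1.5]{BW} combined with \cite{Ki}. For sets of positive lower density it was proved in \cite{BL}.

\item[(E)] If $k\ge2$ and $T$ is a smooth compactly supported field of positive semidefinite symmetric $k\times k$ matrices on $\R^k$, then \cite{Se1,Se2}
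$$
\bigg(\int_{\R^k}(\det T)^{1/(k-1)}\bigg)^{(k-1)/k}\le C_k\int_{\R^k}|\Div T|,
\qquad (\Div T)_i=\sum_j\partial_jT_{ij}.
$$
\end{itemize}

We record two consequences. If $e_1,\dots,e_N$ are locally Lipschitz, then
\begin{equation} \label{rank}
\rank\big(\Gamma(e_i,e_j)(x)\big)_{i,j}\le n(x) \qquad \textrm{for a.e. } x.
\end{equation}
Indeed, at a.e.\ $x$ we have $\Gamma(\theta\cdot e)\le(\Lip(\theta\cdot e))^2$ for all rational $\theta$, hence for all $\theta\in\R^N$. By (B), the right-hand side vanishes on a subspace of codimension at most $n(x)$.

Next, (C) implies that $\mu|_{U_i}\ll\cH^{n_i}$. The set where the upper $n_i$-density of $\mu$ is infinite is $\cH^{n_i}$-null, so
\begin{equation} \label{dens}
\limsup_{r\to0}r^{-n(x)}V(x,r)<\infty \qquad \textrm{for a.e. } x.
\end{equation}

Our first lemma is the integrated maximum principle, with the dissipation terms retained.

\begin{lem} \label{lem:imp}
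Let $\psi_s(z)$ be a bounded Lipschitz function on $[0,s_1]\times X$, and let $w\in L^2(\mu)$. Put $u_s=e^{\psi_s}P_sw$ and $W_s=-\partial_s\psi_s-\Gamma(\psi_s)$. Then for a.e.\ $s$ and all $\xi\in\cF$
\begin{equation} \label{weak}
\int u_s\Gamma(\psi_s,\xi)=\int\Big(\xi\,\partial_su_s+\Gamma(u_s,\xi)+\xi\,\Gamma(\psi_s,u_s)+W_su_s\xi\Big).
\end{equation}
In particular,
\begin{equation} \label{energy}
\frac12\frac{d}{ds}\|u_s\|_2^2=-\int\big(\Gamma(u_s)+W_su_s^2\big).
\end{equation}
\end{lem}

\begin{proof}
Multiplication by a bounded Lipschitz function preserves $\cF$, and
$$
\int\xi\,\partial_su_s=\int\xi u_s\,\partial_s\psi_s-\int\Gamma\big(e^{-\psi_s}u_s,e^{\psi_s}\xi\big).
$$
The Leibniz and chain rules give
$\Gamma(e^{-\psi}u,e^\psi\xi)=\Gamma(u,\xi)+\xi\Gamma(\psi,u)-u\Gamma(\psi,\xi)-u\xi\Gamma(\psi)$.
This proves \eqref{weak}, and $\xi=u_s$ gives \eqref{energy}.
\end{proof}

By (A), we have $W_s\ge0$ for every weight of the form
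\begin{equation} \label{weight}
\psi_s=\frac{(d(\cdot,y)\wedge D)^2}{4(s+\tau)}, \qquad y\in X,\quad D,\tau>0.
\end{equation}

\begin{lem} \label{lem:L2}
For each $R<\infty$ there is a constant $K$ with the following property. Let $y\in X$, $0<D\le R$ and $0<t\le D^2$. Take the weight \eqref{weight} with $\tau=Kt^2/D^2$, and put $u_s=e^{\psi_s}p_s(\cdot,y)$. Then $u_s\simeq q_s(\cdot,y)$ on $B(y,D)$ for $t\le s\le2t$, and
$$
\sup_{t\le s\le 2t}\|u_s\|_2^2+\int_t^{2t}\!\!\int\big(\Gamma(u_s)+W_su_s^2\big)\,ds\lesssim\frac1{V(y,t/D)}.
$$
In particular,
\begin{equation} \label{L2}
\int_{B(y,D)}q_s(\cdot,y)^2\lesssim\frac1{V(y,t/D)}, \qquad t\le s\le 2t.
\end{equation}
The constants are independent of $y$, $D$ and $t$.
\end{lem}

\begin{proof}
Let $h=t/D$, so that $h^2\le t$. If $K$ is large, \eqref{gauss} gives $\exp(2\psi_{h^2})\,p_{h^2}(\cdot,y)\lesssim1/V(y,h)$. Since $\int p_{h^2}(\cdot,y)\le1$, we get $\|u_{h^2}\|_2^2\lesssim1/V(y,h)$. Now integrate \eqref{energy}, starting at time $h^2$. Finally, on $B(y,D)$ and for $s\ge t$,
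$$
0\le \frac{d^2(\cdot,y)}{4s}-\psi_s\le \frac{D^2\tau}{4t^2}=\frac K4. \qedhere
$$
\end{proof}

The next lemma is the uncertainty principle mentioned in Section \ref{sec:desc}.

\begin{lem} \label{lem:unc}
Let $S,S'\subset X$ be bounded Borel sets, and let $t,K>0$. Suppose that there are a point $y_0$ and a bounded Borel function $c$ such that
$$
|d^2(z,y)-d^2(z,y_0)-c(y)|\le Kt, \qquad z\in S,\quad y\in S'.
$$
Then $\int_S\int_{S'}q_t\le e^{K/2}\sqrt{\mu(S)\mu(S')}$.
\end{lem}

\begin{proof}
Put $a(z)=d^2(z,y_0)/4t$ and $b(y)=(c(y)-Kt)/4t$. On $S\times S'$ we have
$$
a(z)+b(y)\le \frac{d^2(z,y)}{4t}\le a(z)+b(y)+\frac K2.
$$
Fix $D>\diam(S\cup S')$. For $\tau>0$, choose a finite $\tau$-dense set $S_\tau\subset S$ and let
$$
\psi_s=\min_{z\in S_\tau}\bigg[\frac{(d(\cdot,z)\wedge D)^2}{4(s+\tau)}-a(z)\bigg].
$$
By locality, $W_s\ge0$ for this finite minimum as well. As $\tau\to0$, we have $\psi_0\le-a+o(1)$ uniformly on $S$, and $\psi_t\ge b-o(1)$ uniformly on $S'$. Applying \eqref{energy} to $w=e^a\one_S$ and letting $\tau\to0$, we get
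$$
\big\|e^bP_t(e^a\one_S)\big\|_{L^2(S')}\le\sqrt{\mu(S)}.
$$
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We will mostly estimate the time average
$$
\bar q_t(x,y)=\frac1t\int_t^{2t}q_s(x,y)\,ds.
$$
The last lemma of this section shows that no power of $t$ is lost in this way. Define
$$
\beta(x,y)=\limsup_{t\to0}\frac{\log q_t(x,y)}{\log(1/t)}.
$$

\begin{lem} \label{lem:time}
Fix $x,y\in X$ and $b\in\R$. If $\bar q_t(x,y)\le t^{-b}$ for all sufficiently small $t$ of the form $2^{-j}$, then $\beta(x,y)\le b$.
\end{lem}

\begin{proof}
Suppose that $f,g\in L^2(\mu)$ vanish outside two sets at distance $r$ from each other. The Davies--Gaffney estimate and the Phragm\'en--Lindel\"of theorem \cite[Proposition 2.2]{CS} give
\begin{equation} \label{DG}
|\langle P_zf,g\rangle|\le\exp\Big(-\operatorname{Re}\frac{r^2}{4z}\Big)\|f\|_2\|g\|_2, \qquad \operatorname{Re}z>0.
\end{equation}
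Let $t$ be small, and take $f=p_{t^4}(\cdot,x)$ and $g=p_{t^4}(\cdot,y)$. By \eqref{gauss} and doubling, their norms are $\lesssim t^{-N}$ for some $N$. Their parts outside $B(x,t)$ and $B(y,t)$, respectively, have norms $\lesssim t^{-N}e^{-c/t^2}$. The function
$$
z\mapsto e^{d^2(x,y)/4z}\,\langle P_{z-2t^4}f,g\rangle
$$
extends $s\mapsto q_s(x,y)$ holomorphically to the disc $|z-3t/2|<t$. Applying \eqref{DG} to the parts inside the two balls, we see that it is $\lesssim t^{-2N}$ in this disc.

Put $\phi(s)=q_{ts}(x,y)$. Cauchy's estimates give $|\phi^{(m)}|\le C_mt^{-2N}$ on $[1,2]$ for every $m$. Taylor's formula on subintervals of length $\ell\le1$, together with the equivalence of norms on polynomials of degree less than $m$, yields
$$
\sup_{[1,2]}|\phi|\le C_m\Big(\ell^{-1}\int_1^2|\phi|+\ell^m\sup_{[1,2]}|\phi^{(m)}|\Big).
$$
Given $\ve>0$, take $\ell=t^\ve$ and $m$ large. Then $q_s(x,y)\lesssim t^{-b-\ve}$ for $t\le s\le2t$ and all small $t=2^{-j}$.
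\end{proof}

\section{An upper estimate of the heat kernel off the diagonal} \label{sec:upper}

By \eqref{gauss} we have $p_t(x,x)\simeq1/V(x,\sqrt t)$, so on-diagonal assumptions can be stated in terms of volumes. Recall that $\delta(\a,n)$ was defined in \eqref{delta}.

\begin{thm} \label{thm:main}
Let $X$ be a Harnack space, let $U\subset X$ be a Borel set, and suppose that $V(x,r)=r^{\a+o(1)}$ as $r\to0$, for a.e.\ $x\in U$. Then $n(x)\le\a$ for a.e.\ $x\in U$, and
$$
\limsup_{t\to0}\frac{\log q_t(x,y)}{\log(1/t)}\le\frac\a2-\delta\big(\a,n(x)\big)
\qquad \textrm{for a.e. } (x,y)\in U\times U.
$$
\end{thm}

We deduce the theorem from a version that allows some oscillation of the volume.

\begin{prop} \label{prop:key}
Let $\a\ge1$, let $0\le m<\a$ be an integer, and put $\delta=\delta(\a,m)$. Let $E,Y\subset X$ be Borel sets such that $n(x)\le m$ on $E$. Suppose that each $x\in E\cup Y$ satisfies
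\begin{equation} \label{vol}
r^\a\le V(x,r)\le r^{\a-\delta}
\end{equation}
for all sufficiently small $r$. Then $\beta(x,y)\le\a/2-\delta$ for a.e.\ $(x,y)\in E\times Y$.
\end{prop}

\begin{proof}
After a countable decomposition, we may assume that $E$ and $Y$ are bounded and that \eqref{vol} holds for all $r\le r_0$, with a common $r_0$. For $r_1>0$, let $E_0$ be the set of $x\in E$ such that
\begin{equation} \label{Edens}
\mu\big(B(x,r)\setminus E\big)\le V(x,r)/4, \qquad 0<r\le r_1.
\end{equation}
As $r_1\to0$, these sets exhaust almost all of $E$. By the Borel--Cantelli lemma and Lemma \ref{lem:time}, it is enough to show that
$$
\Pi_t=\big\{(x,y)\in E_0\times Y : \bar q_t(x,y)>t^{-\a/2+\delta}\big\}
$$
has measure at most $t^\delta$ for all small $t$.

Assume that $(\mu\otimes\mu)(\Pi_t)>t^\delta$. We will reach a contradiction if $t$ is small enough. Implicit constants below may depend on $X,E,Y,\a,m,r_0,r_1$, but not on $t$ or on the points chosen. Put
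$$
A=\a+2, \qquad \g=\frac{(\a-m)\wedge1}4, \qquad \kappa=\frac1{40A^2}.
$$
Then $\delta=\g/(250A^2)\le1/(1000A^2)$. We use the parameters
$$
\rho=t^{4/5}, \qquad \ve=t^\kappa, \qquad \sigma=t/\ve, \qquad \eta=t^{1/(60A)}.
$$
They satisfy $t\ll\sigma\ll\rho$ and $t^{1/2}\le\eta\le\ve$. Finally, write
$$
f_y=d^2(\cdot,y).
$$
For $y\in Y$, these functions are uniformly Lipschitz on the $1$-neighborhood of $E$.

\medskip

STEP 1. \emph{Squared distances are almost harmonic.}
We claim that $\Pi_t$ contains a set of measure at least $t^\delta/2$ of pairs $(x,y)$, which we call \emph{good}, with the following three properties.
\begin{itemize}
\item[(a)] If $\xi$ is Lipschitz and vanishes outside $B(x,5\rho)$, then
$$
\Big|\int\Gamma(f_y,\xi)\Big|\lesssim\frac\sigma\rho\, V(x,\rho)\LIP\xi.
$$
\item[(b)] $\fint_{B(x,\sigma)}|\Gamma(f_y)-4f_y(x)|\lesssim t^{1/2}$.
\item[(c)] If $S\subset B(x,\sigma/2)$ and $\mu(S)\ge V(x,\sigma/2)/2$, then
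$\fint_S\bar q_t(\cdot,y)\gtrsim t^{-\a/2+\delta}$.
\end{itemize}

Fix $D=\diam(E\cup Y)+2$ and $y\in Y$. Take $\tau,\psi_s,u_s$ from Lemma \ref{lem:L2}, and define
$$
v_s=t^{\a/2}u_s, \qquad v=\int_t^{2t}\frac{v_s\,ds}{4(s+\tau)}, \qquad
g^2=v_t^2+v_{2t}^2+\int_t^{2t}\big(\Gamma(v_s)+W_sv_s^2\big)\,ds.
$$
That lemma and \eqref{vol} give $\int g^2\lesssim1$. The function $v$ is continuous. On $B(y,D)$ we have $v\simeq t^{\a/2}\bar q_t(\cdot,y)$ and
$$
\psi_s=\frac{f_y}{4(s+\tau)}, \qquad 0\le W_s=\frac{4f_y-\Gamma(f_y)}{16(s+\tau)^2}\lesssim t^{-2}.
$$
The Cauchy--Schwarz inequality in $s$ therefore gives, on $B(y,D)$,
\begin{equation} \label{vg}
\Gamma(v)\lesssim g^2/t, \qquad \big(4f_y-\Gamma(f_y)\big)v^2\lesssim tg^2.
\end{equation}

Call $(x,y)\in\Pi_t$ good if $\fint_{B(x,r)}g^2\le t^{-2\delta}$ for all $r\le1$. By the weak type $(1,1)$ of the maximal operator, for each $y$ this fails only on a set of $x$ of measure $\lesssim t^{2\delta}$. Hence the good pairs have measure at least $t^\delta/2$.

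Let $(x,y)$ be good. By \eqref{vg} and the Poincar\'e inequality,
\begin{equation} \label{osc}
\Big(\fint_{B(x,r)}|v-v_{B(x,r)}|^2\Big)^{1/2}\lesssim rt^{-1/2-\delta}, \qquad r\le5\rho.
\end{equation}
Summing over dyadic radii, we get $|v(x)-v_{B(x,r)}|\lesssim\rho t^{-1/2-\delta}=t^{3/10-\delta}$. This is $o(t^\delta)$, while $v(x)\gtrsim t^\delta$. Thus
\begin{equation} \label{vlow}
v_{B(x,r)}\gtrsim t^\delta, \qquad r\le5\rho.
\end{equation}
Property (c) follows from \eqref{osc} and \eqref{vlow}.

To prove (a), let $B=B(x,5\rho)$ and $\LIP\xi\le1$, so that $|\xi|\lesssim\rho$. Integrating \eqref{weak} over $[t,2t]$ gives
$$
\int v\,\Gamma(f_y,\xi)=\int\xi(v_{2t}-v_t)
+\int\!\!\int_t^{2t}\Big(\Gamma(v_s,\xi)+\xi\,\Gamma(\psi_s,v_s)+W_sv_s\xi\Big)\,ds.
$$
After the integration in $s$, the four integrands on the right are bounded by constant multiples of $\rho g$, $t^{1/2}g$, $\rho t^{-1/2}g$ and $\rho t^{-1/2}g$, respectively. They vanish a.e.\ outside $B$. As $t\le\rho$, the right-hand side is $O(\rho t^{-1/2-\delta}\mu(B))$. By \eqref{osc}, replacing $v$ by $v_B$ on the left causes an error of the same size. Now \eqref{vlow} gives (a), because
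$$
\rho t^{-1/2-2\delta}=t^{3/10-2\delta}\le t^{1/5}\le\sigma/\rho.
$$

To prove (b), let $B=B(x,\sigma)$. Since $0\le4f_y-\Gamma(f_y)\lesssim1$, the bounds \eqref{vg} and \eqref{osc} yield
$$
v_B^2\fint_B\big(4f_y-\Gamma(f_y)\big)\lesssim t\fint_Bg^2+\fint_B|v-v_B|^2\lesssim t^{1-2\kappa-2\delta}.
$$
Use \eqref{vlow} and the fact that $|f_y-f_y(x)|\lesssim\sigma$ on $B$. The claim is proved.

\medskip

STEP 2. \emph{Gram determinants are small.}
Let $k\ge2$ be the integer with $\a+1/4\le k<\a+5/4$. Put $Y_x=\{y : (x,y) \textrm{ is good}\}$. For $\by=(y_1,\dots,y_k)\in Y^k$, define
$$
M(x,\by)=\Big(\fint_{B(x,\sigma)}\Gamma(f_{y_i},f_{y_j})\Big)_{i,j=1}^k.
$$
We claim that
\begin{equation} \label{det}
\int_{E_0}\int_{(Y_x)^k}\big(\det M(x,\by)\big)^{1/k}\,d\mu^{\otimes k}(\by)\,d\mu(x)\lesssim t^{1/(25A)}.
\end{equation}

Fix $\by\in Y^k$ and $x_0\in E$. Let $B'$ be the set of $x\in B(x_0,\rho)$ for which all the pairs $(x,y_i)$ are good, and suppose that $B'\neq\emptyset$. Write $F=(f_{y_1},\dots,f_{y_k})$, and let $L$ be a Lipschitz constant for $F$ near $E$ that does not depend on $\by$. Choose a cutoff function $0\le\chi\le1$ which equals $1$ on $B(x_0,2\rho)$, vanishes outside $B(x_0,3\rho)$ and has $\LIP\chi\le1/\rho$. Fix $0\le\phi\in C_c^\infty(\R^k)$ with $\phi(\zeta)\ge1$ for $|\zeta|\le L+1$, and put $\phi_\sigma(\zeta)=\sigma^{-k}\phi(\zeta/\sigma)$. Then
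$$
T_{ij}(\zeta)=\int\chi\,\phi_\sigma(\zeta-F)\,\Gamma(F_i,F_j), \qquad \zeta\in\R^k,
$$
is a field to which (E) applies.

By the chain rule, $(\Div T)_i(\zeta)=-\int\chi\,\Gamma(F_i,\phi_\sigma(\zeta-F))$. Let $\omega$ be a measurable function on $\R^k$ with $|\omega|\le1$, and set
$$
H(z)=\int_{\R^k}\omega(\zeta)\phi_\sigma\big(\zeta-F(z)\big)\,d\zeta.
$$
Then $|H|\lesssim1$ and $\LIP(\chi H)\lesssim1/\sigma$. Applying (a) at any point of $B'$, we obtain
$$
\Big|\int_{\R^k}\omega\,(\Div T)_i\Big|=\Big|\int\Gamma(F_i,\chi H)-\int H\,\Gamma(F_i,\chi)\Big|
\lesssim\frac{V(x_0,\rho)}\rho.
$$
Hence $\|\Div T\|_1\lesssim V(x_0,\rho)/\rho$.

Next we bound $T$ from below. If $x\in B'$ and $|\zeta-F(x)|<\sigma$, then $\chi\,\phi_\sigma(\zeta-F)\ge\sigma^{-k}$ on $B(x,\sigma)$. By doubling, $\int_{B(z,\sigma)}V(x,\sigma)^{-1}d\mu(x)\lesssim1$ for every $z$. Fubini's theorem then gives, in the sense of quadratic forms,
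$$
\sigma^{-k}\int_{\{x\in B' :\, |\zeta-F(x)|<\sigma\}}M(x,\by)\,d\mu(x)\lesssim T(\zeta).
$$
On positive semidefinite matrices, the function $\det^{1/k}$ is increasing, concave and homogeneous of degree one. So the last inequality remains true with $M$ and $T$ replaced by $(\det M)^{1/k}$ and $(\det T)^{1/k}$. We integrate it over the $\sigma$-neighborhood $\Omega$ of $F(B')$.

By \eqref{vol}, a $\sigma$-separated subset of $B'$ has $\lesssim\rho^{\a-\delta}\sigma^{-\a}$ points. Hence $|\Omega|\lesssim\sigma^{k-\a}\rho^{\a-\delta}$. H\"older's inequality and (E) give
$$
\int_{B'}\big(\det M(\cdot,\by)\big)^{1/k}\lesssim\int_\Omega(\det T)^{1/k}
\lesssim|\Omega|^{1/k}\|\Div T\|_1
\lesssim\Big(\frac\sigma\rho\Big)^{1-\a/k}\rho^{-\delta/k}\,V(x_0,\rho).
$$
The factor in front of $V(x_0,\rho)$ is $t$ raised to the power
$$
\frac{(1/5-\kappa)(k-\a)-4\delta/5}k\ge\frac{1/20-\kappa/4-\delta}{A}\ge\frac1{25A}.
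$$
Sum over $x_0$ in a maximal $\rho$-separated subset of $E$, and integrate in $\by$. This proves \eqref{det}.

\medskip

STEP 3. \emph{Reduction to a space of finite dimension.}
The good pairs have measure at least $t^\delta/2$, so $\mu(Y_x)\gtrsim t^\delta$ on a set of $x$ of measure $\gtrsim t^\delta$. By \eqref{det}, one of these points $x$ satisfies
$$
\fint_{(Y_x)^k}\big(\det M(x,\cdot)\big)^{1/k}\lesssim t^{1/(25A)-(k+1)\delta}.
$$
Since $(k+1)\delta\le2A\delta\le1/(500A)$, the right-hand side is $o(\eta^2)$. We fix this $x$ and write $B=B(x,\sigma)$ for the rest of the proof.

On locally Lipschitz functions, consider the Hilbertian seminorm $\|f\|^2=\fint_B\Gamma(f)$. The Gram determinant $\det M(x,\by)$ is the product, over $i$, of the squared distances from $f_{y_i}$ to the span of $f_{y_1},\dots,f_{y_{i-1}}$. Suppose that for every subspace of dimension less than $k$, more than half of the points $y\in Y_x$ (in measure) had $f_y$ at distance greater than $\eta$ from it. Choosing $y_1,\dots,y_k$ in turn, we would find that the mean above is at least $2^{-k}\eta^2$, which is false.

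So there are orthonormal functions $e=(e_1,\dots,e_N)$, with $0\le N\le k-1$, and a set $Y'\subset Y_x$ with $\mu(Y')\gtrsim t^\delta$, such that
\begin{equation} \label{dec}
f_y=\theta_y\cdot e+b_y, \qquad |\theta_y|\lesssim1, \qquad \|b_y\|\le\eta, \qquad y\in Y'.
\end{equation}
Here $\theta_y\cdot e$ is the orthogonal projection of $f_y$.

\medskip

STEP 4. \emph{Many of the vectors $\theta_y$ nearly coincide.}
We claim that there is a set $S'\subset Y'$ such that
\begin{equation} \label{packet}
\mu(S')\gtrsim t^\delta\ve^{\a-\g}, \qquad\quad |\theta_y-\theta_{y'}|\le2\ve, \quad y,y'\in S'.
\end{equation}
By the pigeonhole principle, it suffices to cover the vectors $\theta_y$, for at least half of the points $y\in Y'$, by $O(\ve^{-(\a-\g)})$ balls of radius $\ve$. If $N\le m$, this is possible because $m\le\a-\g$.

Let $N>m$, and put $G(z)=(\Gamma(e_i,e_j)(z))_{i,j}$. For $y\in Y'$, the decomposition \eqref{dec} gives $\fint_B|\Gamma(f_y)-G\theta_y\cdot\theta_y|\lesssim\eta$. By (b), the function $G\theta_y\cdot\theta_y$ is then within $O(\eta)$ of a constant, in the mean over $B$. Its mean value is $|\theta_y|^2$, so
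$$
\fint_B\big|G\theta_y\cdot\theta_y-|\theta_y|^2\big|\lesssim\eta\le\ve.
$$
Moreover $\fint_B\tr G=N$. By \eqref{Edens}, \eqref{rank}, Fubini's theorem and Chebyshev's inequality, there is a point $z\in B\cap E$ with the following properties. We have $\rank G(z)\le m$ and $\tr G(z)\lesssim1$, and the quadratic form
$$
Q(\theta)=G(z)\theta\cdot\theta-|\theta|^2
$$
satisfies $|Q(\theta_y)|\lesssim\ve$ for at least half of the points $y\in Y'$.

The coefficients of $Q$ are bounded. Therefore the $\ve$-neighborhood of these vectors $\theta_y$ lies in a set of the form $\{\theta : |\theta|\le C,\ |Q(\theta)|\le C\ve\}$. Since $N>m$, we can rotate coordinates so that the last basis vector is in the kernel of $G(z)$. Then $Q(\theta)=Q'(\theta_1,\dots,\theta_{N-1})-\theta_N^2$. Integrating first in $\theta_N$, we see that the set above has volume $\lesssim\ve^{1/2}$. So $O(\ve^{1/2-N})$ balls of radius $\ve$ cover the vectors in question. As
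$$
N-1/2\le k-3/2<\a-1/4\le\a-\g,
$$
the claim \eqref{packet} follows.

\medskip

STEP 5. \emph{The uncertainty principle.}
For $z\in B(x,\sigma/2)$ we have $B(z,t)\subset B$, and we put $[f](z)=f_{B(z,t)}-f_B$. By doubling and the Poincar\'e inequality,
$$
\int_{B(x,\sigma/2)}|[e]|^2\lesssim\int_B|e-e_B|^2\lesssim\sigma^2\mu(B).
$$
In view of \eqref{Edens}, the set
$$
S=\big\{z\in E\cap B(x,\sigma/2) : |[e](z)|\le C\sigma\big\}
$$
satisfies $\mu(S)\ge V(x,\sigma/2)/2\gtrsim\sigma^\a$, provided that $C$ is large enough.

Let $z\in S$ and $y\in S'$. By \eqref{vol}, \eqref{dec} and the Poincar\'e inequality,
$$
|[b_y](z)|\lesssim\Big(\frac{V(x,\sigma)}{V(z,t)}\Big)^{1/2}\sigma\eta
\le t^{-\delta/2}\ve^{-\a/2}\sigma\eta\le\ve\sigma=t.
$$
The last inequality holds because $\ve^{1+\a/2}=t^{1/(80A)}$ and $1/(60A)-\delta/2\ge1/(80A)$. Since $f_y$ is Lipschitz, we conclude that
$$
f_y(z)=(f_y)_{B(z,t)}+O(t)=(f_y)_B+\theta_y\cdot[e](z)+O(t).
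$$
Fix $y_0\in S'$. By \eqref{packet}, $|(\theta_y-\theta_{y_0})\cdot[e](z)|\lesssim\ve\sigma=t$. Therefore
$$
\big|d^2(z,y)-d^2(z,y_0)-(f_y-f_{y_0})_B\big|\lesssim t, \qquad z\in S,\quad y\in S'.
$$

Apply Lemma \ref{lem:unc} at each time $s\in[t,2t]$, take the average in $s$ and use (c). We get
$$
t^{-\a/2+\delta}\mu(S)\mu(S')\lesssim\int_S\int_{S'}\bar q_t\lesssim\sqrt{\mu(S)\mu(S')},
$$
that is, $\mu(S)\mu(S')\lesssim t^{\a-2\delta}$. On the other hand,
$$
\mu(S)\mu(S')\gtrsim\sigma^\a t^\delta\ve^{\a-\g}=t^{\a+\delta-\kappa\g}.
$$
Thus $t^{3\delta}\lesssim t^{\kappa\g}$. Since $\kappa\g=25\delta/4$, this fails for small $t$. The proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\mu(U)>0$. By \eqref{dens}, $1\le n(x)\le\a$ for a.e.\ $x\in U$.

Let $m<\a$ be an integer. If $\a'>\a$ is close enough to $\a$, then $\a'-\delta(\a',m)<\a$. After removing a null set, we can apply Proposition \ref{prop:key} with $\a'$ in place of $\a$, with $E=\{x\in U : n(x)=m\}$ and with $Y=U$. Letting $\a'$ decrease to $\a$ along a sequence proves the assertion on $E\times U$.

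Where $n(x)=\a$, we need only the bound $\beta(x,y)\le\a/2$. Fix $D,\ve>0$. For a.e.\ $y\in U$, the estimate \eqref{L2} and Chebyshev's inequality show that the set of $x\in B(y,D)$ with $\bar q_t(x,y)>t^{-\a/2-\ve}$ has measure at most $t^\ve$ for small $t$. The Borel--Cantelli lemma and Lemma \ref{lem:time} give the desired bound.
\end{proof}

\section{Lower bounds with a given dimension} \label{sec:gap}

For $\a\ge1$, let $m_\a$ be the largest integer strictly less than $\a$, and put $\delta_\a=\delta(\a,m_\a)/3$.

\begin{thm} \label{thm:gap}
Let $X$ be a Harnack space and let $\a\ge1$. Suppose that for a.e.\ $x$ and a.e.\ $(x,y)$, respectively,
$$
\limsup_{t\to0}t^{\a/2}p_t(x,x)<\infty, \qquad \liminf_{t\to0}t^{\a/2-\delta_\a}q_t(x,y)>0.
$$
Then $\a$ is an integer and $X$ is $\a$-rectifiable.
\end{thm}

Any admissible choice of $\delta_\a$ must tend to zero as $\a$ decreases to an integer $n$. Indeed, $\R^n$ satisfies both hypotheses as soon as $n<\a\le n+2\delta_\a$.

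\begin{proof}[Proof of Theorem \ref{thm:gap}]
The first hypothesis gives $V(x,r)\ge c(x)r^\a$ for a.e.\ $x$ and small $r$. By \eqref{dens}, it follows that $n(x)\le\a$. The second hypothesis, Fatou's lemma and \eqref{L2} with $D=1$ give $V(x,r)\le C(x)r^{\a-2\delta_\a}$ for a.e.\ $x$ and small $r$.

Choose $\a'>\a$ so close to $\a$ that $\delta'=\delta(\a',m_\a)$ satisfies $\delta'>\a'-\a+2\delta_\a$. Then $r^{\a'}\le V(x,r)\le r^{\a'-\delta'}$ for a.e.\ $x$ and small $r$. By Proposition \ref{prop:key},
$$
\beta(x,y)\le\a'/2-\delta'<\a/2-\delta_\a
$$
for a.e.\ pair with $n(x)\le m_\a$. The second hypothesis shows that such pairs form a null set. Hence $m_\a<n(x)\le\a$ a.e. So $\a$ is an integer, and $n(x)=\a$ a.e.

Now (C) gives $\mu\ll\cH^\a$. A bounded set on which $V(x,r)\ge cr^\a$ for all $r\le r_0$, with fixed $c$ and $r_0$, has finite $\cH^\a$-measure. Countably many such sets cover almost all of $X$, and (D) completes the proof.
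\end{proof}

\section{The Li--Yau lower bound with the exact constant} \label{sec:LY}

In this section nothing is assumed about the volume beyond doubling.

\begin{thm} \label{thm:LY}
Let $X$ be a Harnack space satisfying \eqref{LY}. Then there is an integer $n\ge1$ such that
\begin{itemize}
\item[(i)] $X$ is $n$-rectifiable;
\item[(ii)] $\Gamma(f)=(\Lip f)^2$ a.e., for every Lipschitz function $f$;
\item[(iii)] at a.e.\ point, the only pointed Gromov--Hausdorff tangent cone of $X$ is the Euclidean space $\R^n$.
\end{itemize}
\end{thm}

We first show that \eqref{LY} produces a dimension. The reason is that the logarithm of the local heat trace is, up to a bounded error, a convex function of $\log t$.

\begin{lem} \label{lem:dim}
Assume \eqref{LY}, and let $U$ be a ball of radius $1/2$. Then there is $\a\ge0$ such that $\cH^\a(U)<\infty$ and $V(x,r)=r^{\a+o(1)}$ as $r\to0$, for a.e.\ $x\in U$.
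\end{lem}

\begin{proof}
Let $0<\rho\le r\le1$. Inserting \eqref{LY} in \eqref{L2}, with $D=r$ and $s=t=\rho^2$, gives
\begin{equation} \label{conv0}
\int_{B(x,r)}\frac{d\mu(y)}{V(y,\rho)}\lesssim\frac{V(x,\rho)}{V(x,\rho^2/r)}, \qquad x\in X.
\end{equation}
Put $Z(r)=\int_UV(\cdot,r)^{-1}$. Since $X$ is geodesic and doubling, $\mu(U\cap B(x,r))\simeq V(x,r)$ for $x\in U$. A maximal $r/4$-separated subset of $U$ therefore has $\lesssim Z(r)$ points. So $U$ can be split into $\lesssim Z(r)$ Borel sets $Q_i$ of diameter less than $r$. Let $d\nu=V(\cdot,\rho)^{-1}\one_U\,d\mu$. By the Cauchy--Schwarz inequality and \eqref{conv0},
$$
Z(\rho)^2\lesssim Z(r)\sum_i\nu(Q_i)^2\le Z(r)\int\nu\big(B(x,r)\big)\,d\nu(x)\lesssim Z(r)\,Z(\rho^2/r).
$$
Thus $a(s)=\log Z(e^{-s})$ satisfies
$$
a\Big(\frac{s+s'}2\Big)\le\frac{a(s)+a(s')}2+C, \qquad s,s'\ge0.
$$
The function $a$ is nondecreasing, and by doubling it grows at most linearly.

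Fix $s_1>0$, and let $J$ be the supremum over $[0,s_1]$ of $a$ minus its chord. Each point of $[0,s_1]$ is the midpoint between an endpoint and another point of the interval. Hence $J\le J/2+C$, and
$$
a(s)\le a(0)+\frac s{s_1}\big(a(s_1)-a(0)\big)+2C, \qquad 0\le s\le s_1.
$$
Let $\a=\liminf_{s\to\infty}a(s)/s$, and let $s_1\to\infty$ along a sequence realizing this limit. We get
$$
Z(r)\lesssim r^{-\a} \qquad\textrm{and}\qquad Z(r)=r^{-\a+o(1)}.
$$

The first bound and the partitions above show that $\cH^\a(U)<\infty$. The same bound gives $\mu\{x\in U : V(x,r)<r^{\a+\ve}\}\lesssim r^\ve$ for each $\ve>0$. By the Borel--Cantelli lemma along dyadic radii, $V(x,r)\ge r^{\a+o(1)}$ for a.e.\ $x\in U$.

For the opposite bound, let $x\in U$ and $\lambda=\liminf_{r\to0}\log V(x,r)/\log r$. This number is finite by doubling. From \eqref{conv0} with $r=1$ we get $V(x,\rho^2)\lesssim V(x,\rho)/Z(\rho)$. Hence $2\lambda\ge\lambda+\a$, that is, $\lambda\ge\a$.
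\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LY}]
(i) Take $U$ and $\a$ as in Lemma \ref{lem:dim}. By \eqref{LY}, $q_t(x,y)\ge t^{-\a/2+o(1)}$ for a.e.\ $(x,y)\in U\times U$. Theorem \ref{thm:main} then gives $n(x)=\a$ for a.e.\ $x\in U$. In particular, $\a$ is an integer, and it is the same for any two intersecting balls. As $X$ is connected, $n(x)$ equals a constant $n$ a.e. Since $\cH^n(U)<\infty$, assertion (i) follows from (C) and (D).

(ii) We may assume that $f$ is bounded. By (A), it suffices to prove that $\Gamma(f)(x)\ge(\Lip f(x))^2$ at each Lebesgue point $x$ of $\Gamma(f)$ with $\Lip f(x)>0$. Multiplying $f$ by a constant and adding a constant, we may assume that $f(x)=0$, that $\Lip f(x)=1$, and that $f(y_j)/d(x,y_j)\to1$ for some sequence $y_j\to x$. Put $a=\Gamma(f)(x)$. We must show that $a\ge1$.

Fix $R\ge1$. Let $t=d^2(x,y_j)/R^2$, and put
$$
u_s=\exp\Big(\frac{Rf}{2\sqrt t}\Big)\,P_s\one_{B(x,\sqrt t)}, \qquad 0\le s\le t.
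$$
By \eqref{gauss}, $u_s^2\le C_R\exp(-c\,d^2(x,\cdot)/t)$. Since $x$ is a Lebesgue point, it follows that $\int|\Gamma(f)-a|\,u_s^2=o(V(x,\sqrt t))$ as $j\to\infty$, uniformly in $s$. By \eqref{energy},
$$
\frac d{ds}\|u_s\|_2^2\le\frac{R^2}{2t}\int\Gamma(f)u_s^2\le\frac{R^2}{2t}\Big(a\|u_s\|_2^2+o\big(V(x,\sqrt t)\big)\Big).
$$
For large $j$, Gronwall's inequality gives
$$
\|u_t\|_2^2\le2\exp\big(aR^2/2+R\LIP f\big)\,V(x,\sqrt t).
$$

For large $j$ we also have $f\ge(R-2)\sqrt t$ on $B(y_j,\sqrt t)$. On the same ball, \eqref{LY} gives
$$
P_t\one_{B(x,\sqrt t)}\ge c\,\bigg(\frac{V(x,\sqrt t)}{V(y_j,\sqrt t)}\bigg)^{1/2}e^{-(R+2)^2/4},
$$
with $c$ independent of $R$. Hence
$$
\|u_t\|_2^2\ge c^2\exp\big(R(R-2)-(R+2)^2/2\big)\,V(x,\sqrt t).
$$
Comparing the two bounds and letting $R\to\infty$, we obtain $a\ge1$.

(iii) Let $g\colon K\to X$ be one of the bi-Lipschitz maps provided by (i), with $K\subset\R^n$ compact. Let $\vp\colon X\to\R^n$ be a Lipschitz extension of $g^{-1}$. By Kirchheim's metric differentiability theorem \cite{Ki}, for a.e.\ $w\in K$ there is a norm $|\cdot|_w$ on $\R^n$ such that
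$$
d\big(g(w'),g(w'')\big)=|w'-w''|_w+o\big(|w'-w|+|w''-w|\big), \qquad w',w''\in K.
$$
Since $\mu\ll\cH^n$, for $\mu$-a.e.\ $x=g(w)$ this expansion holds, $w$ is a density point of $K$, and $x$ is a $\mu$-density point of $g(K)$. By doubling, every $z\in X$ then lies within $o(d(x,z))$ of $g(K)$.

Consequently the only tangent cone at $x$ is $(\R^n,|\cdot|_w)$, and $\Lip(\theta\cdot\vp)(x)$ is the dual norm of $\theta\in\R^n$. By (ii), for a.e.\ $x$ the square of this dual norm equals $\sum_{i,j}\theta_i\theta_j\Gamma(\vp_i,\vp_j)(x)$ for all rational $\theta$, and hence for all $\theta$. So the norm is Euclidean.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} D.G. Aronson,
\emph{Bounds for the fundamental solution of a parabolic equation},
Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{BL} D. Bate, S. Li,
\emph{Characterizations of rectifiable metric measure spaces},
Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 1--37.

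\bibitem{BW} D. Bate, J. Weigt,
\emph{Alberti representations and rectifiability of metric spaces},
arXiv:2501.02948.

\bibitem{BS} E. Bru\`e, D. Semola,
\emph{Constancy of the dimension for ${\rm RCD}(K,N)$ spaces via regularity of Lagrangian flows},
Comm. Pure Appl. Math. 73 (2020), 1141--1204.

\bibitem{CT} G. Carron, D. Tewodrose,
\emph{A rigidity result for metric measure spaces with Euclidean heat kernel},
J. \'Ec. polytech. Math. 9 (2022), 101--154.

\bibitem{Ch} J. Cheeger,
\emph{Differentiability of Lipschitz functions on metric measure spaces},
Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{CC} J. Cheeger, T.H. Colding,
\emph{On the structure of spaces with Ricci curvature bounded below. III},
J. Differential Geom. 54 (2000), 37--74.

\bibitem{CY} J. Cheeger, S.-T. Yau,
\emph{A lower bound for the heat kernel},
Comm. Pure Appl. Math. 34 (1981), 465--480.

\bibitem{CM} A. Chen, M. Murugan,
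\emph{Bounding martingale dimension by spectral dimension},
arXiv:2610.39312.

\bibitem{CN} T.H. Colding, A. Naber,
\emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications},
Ann. of Math. 176 (2012), 1173--1229.

\bibitem{CS} T. Coulhon, A. Sikora,
\emph{Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem},
Proc. Lond. Math. Soc. 96 (2008), 507--544.

\bibitem{Da} E.B. Davies,
\emph{Heat kernel bounds, conservation of probability and the Feller property},
J. Anal. Math. 58 (1992), 99--119.

\bibitem{DMR} G. De Philippis, A. Marchese, F. Rindler,
\emph{On a conjecture of Cheeger},
in: Measure theory in non-smooth spaces, De Gruyter, 2017, 145--155.

\bibitem{EM} S. Eriksson-Bique, M. Murugan,
\emph{Martingale and analytic dimensions},
arXiv:2609.38583.

\bibitem{Ga} B. Gaveau,
\emph{Principe de moindre action, propagation de la chaleur et estim\'ees sous elliptiques sur certains groupes nilpotents},
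Acta Math. 139 (1977), 95--153.

\bibitem{G1} A. Grigor'yan,
\emph{The heat equation on noncompact Riemannian manifolds},
Mat. Sb. 182 (1991), 55--87.

\bibitem{G2} A. Grigor'yan,
\emph{Integral maximum principle and its applications},
Proc. Roy. Soc. Edinburgh Sect. A 124 (1994), 353--362.

\bibitem{Ha} D. Hanrahan,
\emph{Sharp estimates for Jacobi heat kernels on a ball and on a simplex in the full range of parameters},
arXiv:2611.28330.

\bibitem{Ke} S. Keith,
\emph{Modulus and the Poincar\'e inequality on metric measure spaces},
Math. Z. 245 (2003), 255--292.

\bibitem{Ki} B. Kirchheim,
\emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure},
Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem{KZ} P. Koskela, Y. Zhou,
\emph{Geometry and analysis of Dirichlet forms},
Adv. Math. 231 (2012), 2755--2801.

\bibitem{La} T.J. Laakso,
\emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality},
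Geom. Funct. Anal. 10 (2000), 111--123.

\bibitem{LY} P. Li, S.-T. Yau,
\emph{On the parabolic kernel of the Schr\"odinger operator},
Acta Math. 156 (1986), 153--201.

\bibitem{MN} A. Mondino, A. Naber,
\emph{Structure theory of metric measure spaces with lower Ricci curvature bounds},
J. Eur. Math. Soc. 21 (2019), 1809--1854.

\bibitem{NSS} A. Nowak, P. Sj\"ogren, T.Z. Szarek,
\emph{Genuinely sharp heat kernel estimates on compact rank-one symmetric spaces, for Jacobi expansions, on a ball and on a simplex},
Math. Ann. 381 (2021), 1455--1476; arXiv:1905.10581.

\bibitem{Pl} P. Plewa,
\emph{Sharp estimates for the Jacobi and trigonometric Dunkl heat kernels},
arXiv:2609.02576.

\bibitem{Ra} J.A. Ram\'irez,
\emph{Short-time asymptotics in Dirichlet spaces},
Comm. Pure Appl. Math. 54 (2001), 259--293.

\bibitem{SC} L. Saloff-Coste,
\emph{A note on Poincar\'e, Sobolev, and Harnack inequalities},
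Internat. Math. Res. Notices 1992, no. 2, 27--38.

\bibitem{Se1} D. Serre,
\emph{Divergence-free positive symmetric tensors and fluid dynamics},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Se2} D. Serre,
\emph{Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics},
J. Math. Pures Appl. 127 (2019), 67--88.

\bibitem{St} K.-T. Sturm,
\emph{Analysis on local Dirichlet spaces. III. The parabolic Harnack inequality},
J. Math. Pures Appl. 75 (1996), 273--297.

\end{thebibliography}

\end{document}
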